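\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\bf step #1}\ }

\begin{document}

\title[Classification and stability of self similar blow up]{Classification and sharp stability of self similar blow up for the energy super critical heat equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat equation
$$\pa_tu=\Delta u+|u|^{p-1}u,\ \ x\in\R^3,\ \ p>5.$$
We show that the non constant positive radial self similar profiles form a single sequence $(\Phi_n)_{n\ge1}$, and that every $\Phi_n$ is stable under non radial perturbations along a $\mathcal C^1$ manifold of codimension $n$ or $n+3$. Collot, Rapha\"el and Szeftel obtained codimension $n$ for $n$ large. We prove that the codimension is $n$ for all odd $n$, and for all $n$ if $p$ is large, but that it is $n+3$ if $n$ is even and $p$ is close to $5$. This change of codimension produces non radial self similar profiles.
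\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns singularity formation for
\begin{equation}\label{heat}
\pa_tu=\Delta u+|u|^{p-1}u,\qquad u_{|t=0}=u_0,\qquad x\in\R^3,\quad p>5.
\end{equation}
Let $\al=\frac2{p-1}\in(0,\frac12)$. The scaling $u\mapsto\lambda^\al u(\lambda^2t,\lambda x)$ has critical Sobolev exponent $s_c=\frac32-\al>1$, so the problem is energy super critical. By a \emph{profile} we mean a bounded positive solution of
\begin{equation}\label{prof}
\Delta\Phi-\Lambda\Phi+\Phi^p=0,\qquad \Lambda=\al+y\cdot\nabla.
\end{equation}
It generates the type I blow up solution $\lambda^{-\al}\Phi(x/\lambda)$, $\lambda=\sqrt{2(T-t)}$. The linearized operator
$$\LL=-\Delta+\Lambda-p\Phi^{p-1}$$
is self adjoint with compact resolvent in $L^2_\rho$, $\rho=e^{-|y|^2/2}$. The symmetries give $\LL\Lambda\Phi=-2\Lambda\Phi$ and $\LL\pa_i\Phi=-\pa_i\Phi$.

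\subsection{Type I blow up}

We recall what is known about profiles.

\smallskip\noindent\emph{Radial profiles}. Equation \eqref{prof} has the constant solution $\kappa=\al^{1/(p-1)}$ and the singular solution $\Phi_*=(\al(1-\al))^{1/(p-1)}|y|^{-\al}$. Infinitely many radial profiles were found by shooting in \cite{Troy,BQ,Lepin}, see also \cite{NS}. Pol\'a\v cik and Quittner \cite{PQ} proved that there are only countably many. These results do not say whether the number of oscillations determines the profile, nor whether $\LL$ can have a kernel.

\smallskip\noindent\emph{Stability}. Collot, Rapha\"el and Szeftel \cite{CRS} built by matching, for $n>N(p)$ large, a radial profile $\Phi_n$ such that $\Lambda\Phi_n$ has $n$ zeroes. They proved its non radial stability along a Lipschitz manifold of codimension $n$. Their count of eigenvalues, which follows \cite{BB}, is perturbative in $n$ and includes a numerical check. For the Keller--Segel system, Collot and Zhang \cite{CZ} proved radial stability for profiles of any index with an undetermined finite codimension, and Li, Sun and Zhang \cite{LSZ} obtained the exact non radial count for large index. An explicit profile of an inhomogeneous heat equation is studied in \cite{GKS}.

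\smallskip\noindent\emph{Non radial profiles}. In dimension at least $4$, one obtains non radial profiles by adding dummy variables, see \cite{MRS} for the associated dynamics. In $\R^3$ such profiles are constant \cite{GK}, and to our knowledge no non radial profile was known.

\subsection{Statement of the results}

Our aim is to treat all radial profiles, with no large parameter. We first classify them.

\begin{theorem}[Classification of radial profiles]\label{thmclass}
Let $p>5$. For each $n\ge1$ there is exactly one radial profile $\Phi_n$ such that $\Lambda\Phi_n$ vanishes $n$ times on $(0,+\infty)$. These profiles and $\kappa$ are the only radial ones. The function $\Phi_n$ decreases and crosses $\Phi_*$ exactly $n+1$ times. The value $\Phi_n(0)$ is increasing in $n$ and continuous in $p$.
\end{theorem}

Let $\LL_n$ be the linearized operator at $\Phi_n$. In the span of its eigenfunctions with eigenvalue $\le0$, let $\mathcal U_n$ be the orthogonal complement of $\Lambda\Phi_n,\pa_1\Phi_n,\pa_2\Phi_n,\pa_3\Phi_n$. We set $D_n(p)=\dim\mathcal U_n$, and write $\mathcal C_0$ for the space of continuous functions on $\R^3$ vanishing at infinity.

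\begin{theorem}[Sharp codimensional stability of every $\Phi_n$]\label{thmmain}
Let $p>5$ and $n\ge1$.

\noindent\emph{1. Value of the codimension}: $D_n(p)\in\{n,n+3\}$. Moreover:
\begin{itemize}
\item if $n$ is odd, then $D_n(p)=n$ for all $p>5$;
\item there is $p_1$ such that $D_n(p)=n$ for all $p\ge p_1$ and all $n\ge1$;
\item if $n$ is even, then $D_n(p)=n+3$ for $5<p<5+\ep_n$, for some $\ep_n>0$.
\end{itemize}

\noindent\emph{2. Stable manifold}: there are $\delta>0$ and a $\mathcal C^1$ submanifold $\mathcal M\ni\Phi_n$ of $\mathcal C_0$, of codimension $D_n(p)$, in which $\mathcal C_c^\infty$ functions are dense, with the following property. For $u_0\in\mathcal M$, the solution of \eqref{heat} blows up at a time $T$ and a single point $x_0$, both $\mathcal C^1$ functions of $u_0$, and
\begin{equation}\label{decomp}
u(t,x)=\frac1{\lambda^\al}(\Phi_n+v)\Big(t,\frac{x-x_0}\lambda\Big),\qquad\lambda=\sqrt{2(T-t)},
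\end{equation}
with $\|v(t)\|_{L^\infty}\lesssim\lambda^\delta$.

\noindent\emph{3. Sharpness}: there is $\ep>0$ such that $u_0\in\mathcal M$ as soon as \eqref{decomp} holds on $[0,T)$ with
$$\|u_0-\Phi_n\|_{L^\infty}+|T-\tfrac12|+|x_0|\le\ep,\qquad\|v(t)\|_{L^\infty}\le\ep\lambda^\delta.$$
If $\ker\LL_n=\{0\}$, the factor $\lambda^\delta$ can be omitted here.

\noindent\emph{4. Sobolev norms}: if $u_0\in\mathcal M\cap\dot H^1\cap\dot H^2$, then as $t\to T$,
$$\|v(t)\|_{\dot H^s}\to0\ \ (s_c<s\le2),\qquad\|u(t)\|_{\dot H^s}\lesssim1\ \ (1\le s<s_c),$$
and $\|u(t)\|_{\dot H^{s_c}}=c(1+o(1))\sqrt{|\log(T-t)|}$ with $c=c(n,p)>0$.
\end{theorem}

\begin{theorem}[Non radial profiles]\label{thmnonrad}
For every even $n\ge2$, there are exponents $p^{(i)}\to p_*>5$ and axially symmetric, non radial profiles $\Psi_i$ for $p=p^{(i)}$ which converge uniformly to the profile $\Phi_n$ for $p=p_*$. They satisfy $\Psi_i\lesssim\la y\ra^{-\al}$. Each $\Psi_i$ is the blow up profile, in the sense of \eqref{decomp}, of a solution with $\mathcal C_c^\infty$ data which blows up at a single point.
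\end{theorem}

\noindent{\it Comments on the results}.

\smallskip\noindent{\it 1. On the codimension}. Theorem \ref{thmmain} extends \cite[Theorem 1.2]{CRS} from large $n$ to all non constant radial profiles, and its proof needs no computer. The natural guess that the codimension always equals $n$ is false, and the threshold $N(p)$ of \cite{CRS} must tend to infinity as $p\to5$. The three extra instabilities come from the eigenfunctions $y_i$ of the linearization at $\kappa$. A similar effect is predicted for another equation in \cite[Remark 1.3]{GKS}.

\smallskip\noindent{\it 2. On the proof}. The main new ingredient is an explicit barrier for the Pr\"ufer angle of the linearized equation, built from the unknown profile itself (Lemma \ref{barrier}). It shows that no radial eigenvalue lies in $(-2,0]$. Hence a zero number, of the kind used in \cite{Troy,BQ,Lepin}, is monotone in the shooting parameter. The other tools are classical: a Pohozaev identity in the spirit of \cite{GK}, Sturm theory for $\Lambda\Phi$ as in \cite{BB,CRS}, factorization by a ground state, and degree theory. For the flow we work in $L^\infty$, as in \cite{CZ}.

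\smallskip\noindent{\it 3. What is not proved}. The barrier uses the dimension $3$. For even $n$ we do not determine the exact set of $p$ for which $D_n(p)=n+3$. We also do not show that non radial profiles exist for a whole interval of $p$.

\subsection*{Notations}
We set
$$\beta=1-2\al,\qquad k=2-2\al,\qquad m=1+\frac\al2,$$
and $\la y\ra=\sqrt{1+|y|^2}$, $f_\pm=\max(\pm f,0)$. Time does not appear in sections \ref{secclass} and \ref{secspec}. There we write $t=\log r$ and $s=r^2$, the prime is $d/dt$, and integrals are taken with respect to $dt$.

\subsection*{Organization of the paper}
Section \ref{secclass} contains the barrier, the radial spectral gap and the proof of Theorem \ref{thmclass}. The non radial spectrum is computed in section \ref{secspec}. The proof of Theorem \ref{thmmain} is completed in section \ref{secdyn}, and Theorem \ref{thmnonrad} is proved in section \ref{secbif}.

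\section{Classification of self similar profiles}\label{secclass}

\subsection{The shape of a profile}

To a positive radial solution $\Phi$ of \eqref{prof}, regular at the origin, we associate
$$q=(p-1)\frac{\Lambda\Phi}\Phi,\quad X=2-q=-(p-1)\frac{r\Phi_r}\Phi,\quad P=(p-1)r^2\Phi^{p-1},\quad Y=P-k,$$
and the weights
$$\sigma=r\Phi^2e^{-s/2},\qquad\mu=\sigma X^2,\qquad B=\frac{\sigma'}\sigma=1-s-\al X.$$
Thus $\Phi=\Phi_*$ where $Y=0$, and $\Phi=\kappa$ where $P=2s$. Equation \eqref{prof} becomes
\begin{equation}\label{sys}
P'=qP,\qquad q'=-Y-\Big(\beta-s+\frac\al2q\Big)q=X\Big(1-s-\frac\al2X\Big)-(P-2s),
\end{equation}
with $q(-\infty)=2$. Let $L=\pa_t^2+B\pa_t+P$. If $\mathcal Y_j$ is a spherical harmonic of degree $j$, the equation $(\LL-\nu)(\Phi\zeta\mathcal Y_j)=0$ reads
\begin{equation}\label{eig}
L\zeta+\big(\nu s-j(j+1)\big)\zeta=0.
\end{equation}
Differentiating \eqref{sys} gives
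\begin{equation}\label{LqLY}
Lq=2sq,\qquad LY=mPq^2.
\end{equation}
Finally let $J=q'+qX$ and $E=4-q^2+2q'=X^2+2J$. Using $q''=-Bq'-(P-2s)q$ and eliminating $P-2s$ with \eqref{sys}, we find
\begin{equation}\label{poho}
(\sigma E)'=(\beta-s)\mu,\qquad\Big(\frac{\sigma PJ}s\Big)'=-\frac{m\mu Pq}s.
\end{equation}

We use the following known fact \cite[Lemma 2.1]{PQ}: a non constant positive radial solution of \eqref{prof} on $\R^3$ satisfies
\begin{equation}\label{tail}
\Phi=c_\Phi r^{-\al}(1+O(r^{-2})),\quad c_\Phi>0,\qquad q=O(r^{-2})\quad\text{as }r\to+\infty.
\end{equation}
Integrating $(\sigma q')'=\sigma(2s-P)q$ from infinity, we also get $q'=O(r^{-2})$. Since $P$ is bounded and $B=-s+O(1)$, a non zero solution of \eqref{eig} obeys the usual dichotomy at $+\infty$: the ratio $\zeta'/\zeta$ is bounded if $\Phi\zeta\in L^2_\rho(r>1)$, and tends to $+\infty$ otherwise.

\begin{lemma}[Shape of a profile]\label{shape}
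Let $\Phi$ be a non constant radial profile.

\noindent\emph{1.} We have $E>0$, $|q|<2$ and $\int_\R(s-\beta)\mu=0$.

\noindent\emph{2.} There is $t_\kappa$ such that $P>2s$ before $t_\kappa$ and $P<2s$ after. In particular
\begin{equation}\label{key}
q'\le X\Big(1-s-\frac\al2X\Big)\ \text{ for }t\le t_\kappa,\ \text{ with equality only at }t_\kappa.
\end{equation}

\noindent\emph{3.} We have $qq'<0$ on $[t_\kappa,+\infty)$. The zeroes $t_1<\dots<t_n<t_\kappa$ of $q$ are simple, and $n\ge1$. The function $Y$ has $n+1$ zeroes and $(-1)^nY(+\infty)>0$.

\noindent\emph{4.} We have $s(t_n)<\frac13$.
\end{lemma}

\begin{proof}
By \eqref{poho}, $\sigma E$ increases and then decreases. It vanishes at $\pm\infty$, so $E>0$ and $\int(s-\beta)\mu=0$. Hence $q'>0$ wherever $|q|\ge2$. As $q(-\infty)=2$ and $q(+\infty)=0$, this forces $|q|<2$. So $\Phi$ decreases to $0$, and $\Phi(0)>\kappa$ by \eqref{prof} at the origin. This proves 1 and 2.

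After $t_\kappa$ we have
\begin{equation}\label{qq}
(\sigma qq')'=\sigma\big(q'^2+(2s-P)q^2\big)>0,
\end{equation}
and $\sigma qq'\to0$, so $qq'<0$. The zeroes of $q$ are simple by \eqref{LqLY}. The second identity in \eqref{poho} gives $\int\mu Pq/s=0$, so $n\ge1$. The function $Y$ starts from $-k$, is monotone between zeroes of $q$, and equals $-q'$ at these zeroes. For large $t$, both $Y$ and $Y'$ have the sign of $q$ by \eqref{sys}. This proves 3.

Let $t^\flat<t_\kappa$ be the first zero of $q'$ after $t_n$. By \eqref{key}, $s(t^\flat)<1$. On $(t_n,t^\flat)$ we have $P<4$. Indeed, if $q<0$ there, then $P\le P(t_n)=k-q'(t_n)<k+2$ because $E>0$. If $q>0$, then $q'>0$ and \eqref{sys} gives $P<k+4\al$. The ratio $g=q/q'$ goes from $0$ to $+\infty$ on this interval, and
$$g'=1+Bg+(P-2s)g^2\le1+g+4g^2\le\tfrac54(1+4g^2).$$
Hence $t^\flat-t_n\ge\pi/5$ and $s(t_n)<e^{-2\pi/5}<\frac13$.
\end{proof}

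\subsection{The barrier}

An \emph{angle} of a non zero vector $(Z_1,Z_2)$ is a number $\Theta$ such that $(Z_1,Z_2)$ is a positive multiple of $(\sin\Theta,\cos\Theta)$. If $\zeta$ solves \eqref{eig} with $\nu\le0$, a continuous angle $\vartheta$ of $(\zeta,\zeta')$ satisfies
$$\vartheta'\le\mathcal F(t,\vartheta):=\cos^2\vartheta+B\sin\vartheta\cos\vartheta+P\sin^2\vartheta.$$
We construct a supersolution of this equation. Let
$$c_0=\frac{m(1-\al)}{2-\al},\qquad c_1=2-2c_0=1+\frac{\al^2}{2-\al}.$$
Since $0<\al<\frac12$, we have $\frac56<2c_0<1$ and $c_1-\al>\frac23$.

\begin{lemma}[Barrier]\label{barrier}
Let $\Phi$ be as in Lemma \ref{shape}. There is $\bar t\in(t_n,t_\kappa)$ such that the vector
$$Z=b\,(q,q')-(Y,Y'),\qquad b=\frac{c_0P}s\ \text{ for }t\le\bar t,\qquad b=\frac{mq_+P}{2s}\ \text{ for }t>\bar t,$$
never vanishes and has an angle $\Theta$, smooth away from $\bar t$, with
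$$\Theta'\ge\mathcal F(t,\Theta),\quad\Theta(\bar t+)\ge\Theta(\bar t),\quad\Theta(-\infty)=\frac\pi2,\quad\Theta(+\infty)=\Big(n+\frac32\Big)\pi.$$
If $n$ is even, then $q'(\bar t)>0$ and $\Theta>n\pi$ on $(\bar t,+\infty)$.
\end{lemma}

\begin{proof}
Let $\theta$ be the angle of $(q,q')$ with $\theta(-\infty)=\frac\pi2$, so that $n\pi<\theta<(n+1)\pi$ after $t_n$. The quantity
$$\Omega=q^2P-q'Y=Z_1q'-Z_2q$$
has the sign of $\sin(\Theta-\theta)$. By \eqref{LqLY}, $Z_1'-Z_2=b'q$ and $Z_2'+BZ_2+PZ_1=b'q'+2sbq-mPq^2$. Hence
\begin{equation}\label{defR}
\mathcal R:=|Z|^2\big(\Theta'-\mathcal F(t,\Theta)\big)=-b'\Omega+qZ_1(mPq-2sb).
\end{equation}

\step1 Choice of $\bar t$. Let $n$ be odd. At $t_\kappa$ we have $q'>0$ and $X>2$, so \eqref{key} gives $s<1-\al$ and $Y=2s-k<0$. As $Y(t_n)>0$, the function $Y$ has a zero in $(t_n,t_\kappa)$, and we call it $\bar t$.

Let $n$ be even. The function $q'-qX$ is positive at $t_n$ and negative on $[t_\kappa,+\infty)$. We call $\bar t$ its last zero. There \eqref{key} gives $s+(1-\frac\al2)q<1-\al$, and hence $mq<2c_0$. So $b$ jumps down at $\bar t$.

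In both cases
\begin{equation}\label{region}
s<1-\al\quad\text{and}\quad P>2s\qquad\text{for }t\le\bar t.
\end{equation}

\step2 Sign of $\mathcal R$ for $t<\bar t$. Here $b'=-Xb$. Let $\eta=q'-sq=-Y-\beta q-\frac\al2q^2$. From \eqref{defR} and $m/c_0-1=1/(1-\al)$ we get
$$S:=\frac{\mathcal R}b=q^2P\Big(c_1+\frac\al2q\Big)-XY\eta-\frac s{1-\al}q^2Y.$$
If $Y\ge0$, we expand and use \eqref{region}:
$$S\ge XY^2+X\beta qY+kq^2\Big(c_1+\frac\al2q\Big)+(c_1+\al-1)q^2Y\ge XY^2+X\beta qY+\frac{k^2}2q^2.$$
This is nonnegative because $X\beta^2<4\beta^2<k^2$.

If $Y<0\le\eta$, all the terms of $S$ are nonnegative. If $Y<0$ and $\eta<0$, it suffices to show
\begin{equation}\label{last}
q^2P\Big(c_1+\frac\al2q\Big)\ge X|Y||\eta|.
\end{equation}
In this case
$$|Y|+|\eta|=\beta q+\frac\al2q^2,\qquad P=\frac X2(k+\al q)+|\eta|.$$
For $q>0$ this gives $|Y||\eta|\le q^2/4$ and $P\ge X/2$, which implies \eqref{last}. For $q<0$ it gives $|Y|\le q^2/4$, so $X|Y|\le q^2$. Moreover $|\eta|<-q'<X(2+q)/2$ because $E>0$, and $k+\al q=\frac12(2+q)+\frac12\beta X$. Therefore $P>\frac32|\eta|$. Since $c_1+\frac\al2q>\frac23$, \eqref{last} follows.

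\step3 Winding for $t\le\bar t$. We claim that $Z$ is never a nonpositive multiple of $(q,q')$. Otherwise $(Y,qP)=c\,(q,q')$ with $c\ge b>2c_0>\frac56$. Then $q\ne0$, and \eqref{sys} gives
$$c+\frac Pc=s-\beta-\frac\al2q<s+3\al-1<1.$$
So $c<1$ and $P/c>2s$, whence $c<3\al-1<\frac12$, a contradiction. Thus $Z\ne0$. Also $Z(-\infty)$ is a positive multiple of $(1,0)$. We may then take $\Theta(-\infty)=\frac\pi2$, and $|\Theta-\theta|<\pi$ up to $\bar t$.

\step4 The region $t>\bar t$. Let $n$ be odd. At $\bar t$ we have $Z_1=bq$, so $n\pi<\Theta(\bar t)<(n+1)\pi$ by step 3. After $\bar t$ we have $b=0$, $Z=(|Y|,|q|P)$ and $\mathcal R=mPq^2|Y|>0$. We take $\Theta(\bar t+)=(n+1)\pi$, and then $\Theta\to(n+\frac32)\pi$.

Let $n$ be even. We claim that $\Omega>0$ on $[t_n,+\infty)$. We have $\Omega(t_n)=Y^2>0$ and $(\sigma\Omega)'=\sigma q(mPq^2-2sY)$, which proves the claim as long as $Y\le0$. Once $Y>0$, the claim is clear if $q'\le0$. If $q'>0$, then $s<1$ by \eqref{key}, so $Y+q'<q$ by \eqref{sys}, and $q'Y<q^2/4<q^2P$.

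Hence $0<\Theta-\theta<\pi$ at $\bar t$, and we keep this determination afterwards. Decreasing $b$ then increases $\Theta$, so the jump has the right sign. After $\bar t$ we have $b'/b=q'/q-X<0$ and $\mathcal R=-b'\Omega>0$. Finally $Z\to(-Y(+\infty),0)$ with $Y(+\infty)>0$, so $\Theta\to(n+\frac32)\pi$.
\end{proof}

\begin{lemma}[Comparison]\label{compar}
Let $\zeta$ be an eigenfunction of \eqref{eig} with $j\ge0$ and $\nu\le0$. Choose its sign and its angle $\vartheta$ so that $(n+1)\pi<\vartheta<(n+2)\pi$ for large $t$. Then $\vartheta\ge\Theta$ on $\R$.
\end{lemma}

\begin{proof}
If $\vartheta<\Theta$ at some point, this persists afterwards. For large $t$, the function $g=\cot\vartheta-\cot\Theta$ is then positive and bounded. But $g'\ge(-B-\cot\vartheta-\cot\Theta)g=(s+O(1))g$, a contradiction.
\end{proof}

\begin{proposition}[Radial spectral gap]\label{radial}
Let $\Phi$ be as in Lemma \ref{shape}. On radial functions, $\LL$ has exactly $n$ eigenvalues below $-2$, and none in $(-2,0]$.
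\end{proposition}

\begin{proof}
Since $q$ has $n$ zeroes, $-2$ is the $(n+1)$-th eigenvalue. Suppose that the next one is $\nu\le0$. Its eigenfunction has $n+1$ zeroes, so $\vartheta(-\infty)=\frac\pi2$ in Lemma \ref{compar}. Let $P_0=(p-1)\Phi(0)^{p-1}$. As $s\to0$ we have $P\sim P_0s$ and $q'\sim-\frac23(P_0-2)s$, and
$$\cot\vartheta=-\frac{P_0+\nu}3s+o(s),\qquad\cot\Theta=-\frac{P_0}3\,\frac{2c_0P_0+6-4c_0}{2c_0P_0+k}\,s+o(s).$$
As $6-4c_0>k$, we get $\vartheta<\Theta$ near $-\infty$. This contradicts Lemma \ref{compar}.
\end{proof}

\subsection{Proof of Theorem \ref{thmclass}}

For $a>\kappa$, consider the radial solution with $\Phi(0)=a$. Let $(-\infty,T_a)$ be the maximal interval on which it is positive and $|q_a|<2$, and let $N(a)$ be the number of zeroes of $q_a$ there. By Lemma \ref{shape}, the non constant radial profiles correspond exactly to $T_a=+\infty$. Since $P/s$ decreases, \eqref{qq} shows:
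\begin{equation}\label{onemore}
\text{once }P_a<2s,\text{ the function }q_a\text{ has at most one more zero before }T_a.
\end{equation}

\step1 $N$ is locally constant where $T_a<+\infty$. Here $q_a(T_a)=2(-1)^{N(a)}$, and it suffices to show $q_a'(T_a)\ne0$. If $q=2$ and $q'=0$ at $T_a$, then $\Phi=\kappa$ and $\Phi_r=0$ there, so $\Phi\equiv\kappa$. If $q=-2$ and $q'=0$, then $E=0$. By \eqref{poho} this forces $s>\beta$, so $2q''=E'<0$, and $q<-2$ just before $T_a$. Both cases are impossible. The same argument shows that $N$ is locally constant in $(a,p)$.

\step2 The jump at a profile. Let $a_0$ give a profile with $n$ zeroes, and let $\zeta$ be the regular solution of $L\zeta=0$ with $\zeta(-\infty)=1$. By Proposition \ref{radial} and Sturm's theorem, $\zeta$ has $n+1$ zeroes and $\zeta'/\zeta\to+\infty$. Fix $t_0>t_\kappa$ at which $s>12$, $(-1)^{n+1}\zeta>0$ and $\zeta'/\zeta>3$.

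Let $a\ne a_0$ be close to $a_0$. By \eqref{onemore}, $N(a)\in\{n,n+1\}$. The function $z=\log(P_a/P_{a_0})$ satisfies $z'=q_a-q_{a_0}$ and
$$z''+\Big(\beta-s+\frac\al2(q_a+q_{a_0})\Big)z'+\tilde Pz=0,$$
with $\tilde P$ between $P_a$ and $P_{a_0}$. So $\tilde P<2s$ on $[t_0,T_a)$. As $a\to a_0$, $z/(a-a_0)$ converges in $\mathcal C^1_{loc}$ to a positive multiple of $\zeta$. Hence $g=z'/z>3$ at $t_0$. This persists, because $g=3$ implies $g'\ge-9+3(s-1)-2s>0$.

Thus $z$ and $z'$ keep the sign of $(-1)^{n+1}(a-a_0)$ and grow exponentially. Since $|z'|<4$, $T_a$ is finite, and $q_a(T_a)$ has the sign of $z'$. We conclude that
$$N(a)=n\ \text{ for }a<a_0,\qquad N(a)=n+1\ \text{ for }a>a_0.$$
So the values of $a$ giving profiles form a closed discrete subset of $(\kappa,+\infty)$, the function $N$ is nondecreasing, and each $n$ occurs at most once.

\step3 Conclusion. At $a=\kappa$ we have $\pa_a\Phi=1-r^2/3$. So for $a$ close to $\kappa$, $q_a>0$ for $r\le2$ and $\Phi(2)<\kappa$. By \eqref{onemore}, $N(a)\le1$.

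As $a\to+\infty$, $a^{-1}\Phi(a^{-1/\al}r)$ converges in $\mathcal C^2_{loc}$ to the radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$. This solution is positive and decreasing, and $\Lambda Q$ changes sign infinitely often \cite[Lemma 2.3]{CRS}. It also satisfies $q>-2$, since \eqref{poho} with $s$ replaced by $0$ gives $E>0$. Hence $N(a)\to+\infty$, and every $n\ge1$ occurs.

The value $\Phi_n(0)$ is the point where $N$ jumps from $n$ to $n+1$. It therefore increases with $n$, and it is continuous in $p$ by step 1. The other claims are in Lemma \ref{shape}. \qed

\section{Spectral gap in weighted norms}\label{secspec}

On spherical harmonics of degree $1$, the first eigenvalue of $\LL_n$ is $-1$, because $\pa_r\Phi_n<0$. We denote the second one by $\nu_n(p)>-1$. It has multiplicity $3$ in this sector. Hence part 1 of Theorem \ref{thmmain} follows from Proposition \ref{radial} and the next statement.

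\begin{proposition}[Non radial spectrum]\label{nonradial}
Let $p>5$ and $n\ge1$.

\noindent\emph{1.} All eigenvalues of degree $j\ge2$ are positive, and so is the third eigenvalue of degree $1$.

\noindent\emph{2.} We have $\nu_n(p)>0$ if $n$ is odd, or if $p\ge p_1$ for some $p_1$ independent of $n$.

\noindent\emph{3.} If $n$ is even, then $\nu_n(p)\to-1$ as $p\to5$.
\end{proposition}

\begin{proof}
\step1 The case $j\ge2$. By \eqref{sys} and \eqref{LqLY}, $6X-LX=E+(1+\al)X^2>0$. If $\zeta>0$ is the ground state of \eqref{eig}, then
$$\nu\int\sigma s\zeta X=\int\sigma\zeta\big(j(j+1)X-LX\big)>0.$$

\step2 Reduction for $j=1$. The ground state is $X/r$. With $\zeta=hX/r$, \eqref{eig} becomes
\begin{equation}\label{eqh}
(\mu h'/s)'+(\nu+1)\mu h=0.
\end{equation}
We test it against $H=s(4-X)/X>0$. This function satisfies $\mu H'/s=2\sigma E$, so it is increasing.

The second eigenfunction $h$ changes sign once and $\int\mu h=0$. By \eqref{eqh} we may assume $h'>0$. Then $\int\mu hH>0$, and \eqref{poho} gives
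$$(\nu_n+1)\int\mu hH=2\int h'\sigma E=2\int\mu hs.$$
Testing also against $s$, we obtain the two identities
\begin{equation}\label{tests}
\nu_n\int\mu hH=\int\mu h(2s-H),\qquad\nu_n\int h'\sigma E=\int h'\sigma(2X^2-E).
\end{equation}
We write $\omega=s\sigma$. When $n$ is even, $t^\sharp\in(t_n,t_\kappa)$ denotes the last zero of $q'$. Then $t^\sharp>\bar t$, $s(t^\sharp)<1$, and $q>0>q'$ after $t^\sharp$.

\step3 Odd $n$. For $T\in\R$, let $s_T=e^{2T}$ and let $\la\cdot\ra_\mp$ be the averages for $\mu\,dt$ on $t<T$ and on $t>T$. We claim that for every $T$,
\begin{equation}\label{avg}
\la2s-H\ra_+>\la2s-H\ra_-.
\end{equation}
As $h'>0$ and $\int\mu h=0$, this gives $\int\mu h(2s-H)>0$ by Fubini, and hence $\nu_n>0$.

We have $\mu'/\mu=B+2X'/X=s-1+2(P-2s)/X$. The first form and $E>0$ give $\mu'/\mu<5$. The second gives $\mu'/\mu\ge-1-s$, since $X>2$ after $t_\kappa$. Integrating $(\mu(s_T-s))'$ over $t<T$ yields $\la s\ra_-\le\frac57s_T$. Also $\la s\ra_-\le\beta<1$ by Lemma \ref{shape}. Hence
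\begin{equation}\label{in}
\la2s-H\ra_-<\min\big(2,\tfrac{10}7s_T\big).
\end{equation}
Integrating $(\mu(1-s_T/s))'$ over $t>T$ yields $\la s\ra_++1-s_T\ge3s_T\la1/s\ra_+$. By Jensen's inequality, $\gamma=\la s\ra_+/s_T>1$ satisfies $\gamma(1+(\gamma-1)s_T)\ge3$. Hence
\begin{equation}\label{out}
\la s\ra_+\ge\min\big(2,\tfrac32s_T\big),\qquad\la s\ra_+\ge2s_T\ \text{ if }s_T\le\tfrac12.
\end{equation}
If $T\ge t_n$, then $H<s$ on $t>T$, and \eqref{avg} follows from \eqref{in} and \eqref{out}.

If $T<t_n$, then $s_T<\frac12$, and it suffices to prove $\la H\ra_+\le\frac54\la s\ra_+$. This means
$$\int_T^{+\infty}\omega\,g(X)\ge0,\qquad g(X)=\tfrac94X^2-4X.$$
Before $t_n$ we have $2\omega'/\omega=2(3-s-\al X)\ge5-X\ge-g(X)$, so $\int_T^{t_n}\omega g\ge-2\omega(t_n)$. After $t_n$ we have $X>2$ and $B\le\beta-s$. With $s_n=s(t_n)$, this gives
$$0=\int_{t_n}^{+\infty}(\sigma(s-s_n))'\le\int_{t_n}^{+\infty}\omega\,(2+\beta+s_n-s).$$
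Therefore
$$2\omega(t_n)=2\int_{t_n}^{+\infty}\omega\big(s-2-\beta+\al(X-2)\big)\le\int_{t_n}^{+\infty}\omega\,(X-1)\le\int_{t_n}^{+\infty}\omega\,g(X),$$
and \eqref{avg} is proved.

\step4 The third eigenvalue. By step 3 we may take $n$ even. Suppose that the third eigenvalue is $\nu\le0$. Its eigenfunction $h$ has two zeroes. By \eqref{eqh}, $h'$ has exactly one zero $t_*$, which lies between them. We may assume $h'>0$ before $t_*$. Then $\int_{-\infty}^{t_*}\mu h=0$ and $\int_{-\infty}^{t_*}\mu hs>0$. Testing against $H$ on $(-\infty,t_*)$ gives
$$h(t_*)\int_{-\infty}^{t_*}\mu H>(\nu+1)\int_{-\infty}^{t_*}\mu hH=2(h\sigma E)(t_*)+2\int_{-\infty}^{t_*}\mu hs.$$
So $G(t)=2\sigma E-\int_{-\infty}^t\mu H$ is negative at $t_*$. Since $G(-\infty)=0$ and $G'/\mu=2\beta-2s-H$ decreases, $G$ stays negative after $t_*$.

Next, $(\omega X)'/(\omega X)=3-s-\al X+X'/X$. This is at least $2-\frac\al2X$ before $t_\kappa$, by \eqref{key}. It is at least $3-s-\al X$ after $t_\kappa$, where $X<2$. In both cases it exceeds $\frac13(4-X)$ if $s\le\frac54$. As $\mu H=\omega X(4-X)$, we get
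$$G\ge\sigma(2E-3sX)\qquad\text{for }s\le\tfrac54.$$
At $t^\sharp$ we have $E=X(4-X)>2X$, so $G(t^\sharp)>0$. Hence $t_*>t^\sharp$, and at $t_*$
\begin{equation}\label{alt}
s\ge\tfrac54\qquad\text{or}\qquad E<\tfrac32sX.
\end{equation}

We now apply Lemma \ref{compar}, and evaluate everything at $t_*$. The function $\zeta$ has one zero after $t_*$, so $n\pi<\Theta\le\vartheta<(n+1)\pi$. Thus $Z_1>0$ and
$$M:=1-\frac{X'}X=-\frac{\zeta'}\zeta\ge-\frac{Z_2}{Z_1}>\frac{qP}{Z_1}.$$
Since $q'<0$, \eqref{sys} gives $Z_1<q(b+\beta-s+\frac\al2q)$. The number $\beta-s+\frac\al2q$ is less than $1-s-\frac\al2X$, and if it is positive, then $P>2s$ by \eqref{sys}. Using $mq<\frac52$ we obtain
$$1>M>\frac{2s}{\frac52+(1-s)_+}.$$
This excludes $s\ge\frac54$, so $E<\frac32sX$ by \eqref{alt}. Now $M=\frac12(X-2+E/X)$. As $X<2$, we get $M<\frac34s$, which excludes $s\ge1$. Finally $J>0$ after $t_n$ by \eqref{poho}, so $X<E/X$ and $M<\frac32s-1$. For $s\le1$ this is at most $\frac12s<\frac47s$, a contradiction.

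\step5 Even $n$ and $p$ large. By \eqref{tests} it suffices to prove
\begin{equation}\label{suff}
2X^2-E=4-8q+3q^2-2q'>0\quad\text{on }\R.
\end{equation}
This holds before $t_1$, where $J<0$ by \eqref{poho}. It holds where $q\le0$, since $q'<X$ there by \eqref{key}. Let $z=\log(P/k)$ and $V(z)=2(e^z-1-z)$. We claim that for $\al$ small, uniformly in $n$,
\begin{equation}\label{small}
\tfrac12q^2+V(z)\le0.15\qquad\text{on }[t_2,t^\sharp].
\end{equation}
Assume \eqref{small}. After $t^\sharp$ we have $0<q<\frac23$ and $q'<0$, which gives \eqref{suff}. On $[t_2,t^\sharp]$ we have $V\ge\frac14Y_-^2-O(\al)$. Where $q>0$, \eqref{sys} and Cauchy--Schwarz then give
$$q'+\tfrac52q\le Y_-+\tfrac52q+O(\al)\le\sqrt{16.5\times0.15}+O(\al)<\tfrac{13}8.$$
Since $4-8q+3q^2\ge\frac{13}4-5q$, \eqref{suff} follows.

We prove \eqref{small}. The energy $\mathcal E=\frac12e^{\al z}q^2+k\int_0^ze^{\al\xi}(e^\xi-1)d\xi$ satisfies $\mathcal E'=(s-\beta)e^{\al z}q^2$. For $s\le1$, $E>0$ gives $P<6$, so $\mathcal E$ can increase only by $O(\al)$ there. As $k<P(t_1)<4$, it follows that $z$ is bounded on $[t_1,t^\sharp]$ and that $\mathcal E=\frac12q^2+V+O(\al)$. Since $V(-0.4)<0.141$, it suffices to show that $z_2:=z(t_2)<0$ satisfies $z_2>-0.4$.

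On $[t_1,t_2]$ we have $s<\frac13$, $q\le0$ and $P<4$. The function $w=\sqrt\sigma\,q$ solves $w''+(P-s-\frac14B^2-\frac\al2q')w=0$, with a coefficient less than $4$. So $t_2-t_1\ge\frac\pi2$ and $s(t_1)<0.015$. From \eqref{poho} and $\mu'/\mu<5$ we get $4-2Y=E\ge\frac45(\beta-s)$ at $t_1$. Hence $Y(t_1)<1.61$ and $V(z(t_1))<0.43$.

Let $\rho_0=re^{-s/2}$ and $\mathcal V=\frac12q^2+V+\frac12(1-s)qz$. Since $z'=q$ and $q'=-V_z-(1-s)q+O(\al)$, we have
$$(\rho_0\mathcal V)'=\rho_0'\,W(z)-\rho_0sqz+O(\al)\rho_0,\qquad W=V-\tfrac12zV_z.$$
The function $W$ decreases and $W(0)=0$. While $z\ge0$, we have $V\ge z^2$, so $|q|z\le1.1\,\mathcal V$ and the right side is at most $1.1\,s\rho_0\mathcal V+O(\al)\rho_0$. Once $z\le0$, it is at most $\rho_0'W(z_2)+O(\al)\rho_0$. We integrate, using $\int_{t_1}^{t_2}s\le\frac16$ and $\rho_0(t_1)\le e^{-\pi/2+1/6}\rho_0(t_2)$:
$$|z_2|(1-e^{-|z_2|})=V(z_2)-W(z_2)\le0.43\,e^{-\pi/2+0.35}+O(\al)<0.13.$$
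As $0.4(1-e^{-0.4})>0.13$, we get $|z_2|<0.4$.

\step6 Even $n$ and $p\to5$. Here $\beta\to0$ and $n$ is fixed. The maximum of $\sigma E$ is reached at the point $t_0$ where $s=\beta$. We claim that it tends to $0$.

Before $t_0$, the functions $P$ and $E$ are bounded, $\sigma\le P^\al$, and $0\le(\sigma E)'\lesssim\beta$. If the claim fails along a sequence, then $P$ is bounded below on an interval ending at $t_0$ whose length tends to infinity. There $w=P^{\al/2}-k^{\al/2}$ solves
$$w''+(\beta-s)w'+gw=0,\qquad g=\frac\al2P^{\al/2}\frac Yw\ge c>0.$$
By Sturm's theorem the number of zeroes of $w$ tends to infinity. This is impossible, as $Y$ has $n+1$ zeroes.

Thus $\int_{t_0}^{+\infty}(s-\beta)\mu\to0$. Since $\mu\,dt=(p-1)^2\Phi_r^2\rho r^2dr$, we get $\Phi_r\to0$ in $L^2_{loc}(0,+\infty)$. Moreover $q'(t_\kappa)<0$ and \eqref{key} give $s(t_\kappa)>\frac12$. Hence $\liminf\Phi/\kappa\ge1$, locally uniformly.

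The linearized operator at $\kappa$ is $-\Delta+y\cdot\nabla-2$, and $y_1$ is an eigenfunction with eigenvalue $-1$. So given $\ep>0$, there are $r_0>0$ and $\varphi\in\mathcal C_c^\infty(r_0,+\infty)$ such that $y_1\varphi(r)$ has Rayleigh quotient at most $-1+\ep+o(1)$ for $\LL_n$.

On the other hand $\int s\mu=\beta\int\mu$, so the region $r\ge r_0/2$ carries at most a fraction $4\beta/r_0^2$ of the mass of $\mu$. Take for $h$ a cut off equal to $1$ on $r\le r_0/2$ and to $0$ on $r\ge r_0$. By \eqref{eqh}, $h\,\pa_1\Phi_n$ has Rayleigh quotient $-1+o(1)$. The two test functions have disjoint supports, so $\nu_n(p)\le-1+\ep+o(1)$.
\end{proof}

\section{Dynamical control of the flow}\label{secdyn}

\subsection{The linear flow}

In this subsection and the next, $\Phi$ is any profile with $\Phi\lesssim\la y\ra^{-\al}$, radial or not. Let $A=-\Delta+\Lambda$, and let $\mathcal X_\gamma$ be the space of continuous functions with norm $\sup\la y\ra^\gamma|f|$. Mehler's formula
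$$e^{-\tau A}f(y)=\frac{e^{-\al\tau}}{(2\pi)^{3/2}}\int f\big(e^{-\tau}y+\sqrt{1-e^{-2\tau}}\,\xi\big)\rho(\xi)d\xi$$
defines a strongly continuous semigroup on $\mathcal C_0$. It gives $e^{-\tau A}\la y\ra^{-\gamma}\lesssim e^{-\al\tau}\la e^{-\tau}y\ra^{-\gamma}$. Hence, for $c\ge0$ and $0<\gamma\ne\al$,
\begin{equation}\label{res}
(A+c)^{-1}:\mathcal X_\gamma\to\mathcal X_{\min(\gamma,\al)}\cap W^{1,\infty}\quad\text{is bounded.}
\end{equation}
Let $\Pi$ be the spectral projection of $\LL$ on $(-\infty,0]$. We fix $\delta>0$ such that $2\delta$ is less than $\al/2$ and less than the first positive eigenvalue.

\begin{lemma}[Linear bounds]\label{linear}
\emph{1.} If $f\in H^1_\rho$ solves $(A+c)f=Wf$ with $c\ge0$ and $W\in\mathcal C_0$, then $f\in\mathcal X_\gamma$ for all $\gamma<\al$. In particular $\Pi$ is bounded on $\mathcal C_0$.

\noindent\emph{2.} If $f\in\mathcal C_0$ and $\Pi f=0$, then $\|e^{-\tau\LL}f\|_{L^\infty}\lesssim e^{-2\delta\tau}\|f\|_{L^\infty}$.
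\end{lemma}

\begin{proof}
Write $W=W_1+W_2$ with $W_1\in\mathcal C_c$ and $\|W_2\|_{L^\infty}$ small, and let $R=(A+c)^{-1}$. Then $f=\sum_{i\ge0}(RW_2)^iR(W_1f)$ in $L^2_\rho$. By elliptic regularity $W_1f\in\mathcal C_c$, so the series converges in $\mathcal X_\gamma$.

The bound in 2 holds for the $L^2_\rho$ norm. By interior parabolic estimates it holds uniformly on any fixed ball. Outside a large ball $p\Phi^{p-1}\le\al/2$, so $e^{-2\delta\tau}$ is a supersolution there, and the maximum principle concludes.
\end{proof}

\subsection{The renormalized flow}

In the variables \eqref{decomp}, with $\tau=-\log\lambda$ up to a constant, \eqref{heat} reads
\begin{equation}\label{ren}
\pa_\tau v+\LL v=\mathcal N(v):=|\Phi+v|^{p-1}(\Phi+v)-\Phi^p-p\Phi^{p-1}v.
\end{equation}

\begin{proposition}[Decaying solutions]\label{LP}
There is a $\mathcal C^1$ map $g$ from a ball of $\mathcal C_0\cap\ker\Pi$ to the range of $\Pi$, with $g(0)=0$ and $Dg(0)=0$, whose graph $\mathcal W$ has the following properties. If $v(0)\in\mathcal W$, the solution of \eqref{ren} is global and
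\begin{equation}\label{point}
|v(\tau,y)|\lesssim e^{-\delta\tau}\la y\ra^{\delta-\al}+e^{-\al\tau}.
\end{equation}
Conversely, $v(0)\in\mathcal W$ if $\sup_{\tau\ge0}e^{\delta\tau}\|v(\tau)\|_{L^\infty}$ is small. If $\ker\LL=\{0\}$, the converse holds without the factor $e^{\delta\tau}$.
\end{proposition}

\begin{proof}
We use the Lyapunov--Perron method. A function $v=O(e^{-\delta\tau})$ solves \eqref{ren} if and only if, for some $f\in\ker\Pi$,
$$v(\tau)=e^{-\tau\LL}f+\int_0^\tau e^{-(\tau-\tau')\LL}(1-\Pi)\mathcal N(v)d\tau'-\int_\tau^{+\infty}e^{(\tau'-\tau)\LL}\Pi\mathcal N(v)d\tau'.$$
The map $\mathcal N$ is $\mathcal C^2$ on $\mathcal C_0$ and vanishes to second order at $0$. The operators $e^{\tau\LL}\Pi$ are bounded for $\tau\ge0$. By Lemma \ref{linear}, for $f$ small the right side is a contraction on a small ball for the norm $\sup e^{\delta\tau}\|v\|_{L^\infty}$. Its fixed point is $\mathcal C^1$ in $f$, and we set $g(f)=\Pi v(0)$. If $\ker\LL=\{0\}$, then $e^{\tau\LL}\Pi$ decays exponentially, and the same argument applies in the unweighted norm.

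To prove \eqref{point}, note that $\pa_\tau v+Av=Wv$ with $|W|\le C(\la y\ra^{-2}+e^{-\delta\tau})$. The operator $\pa_\tau+\Lambda$ annihilates $e^{-\delta\tau}|y|^{\delta-\al}$ and $e^{-\al\tau}$. Consider
$$K\exp\Big(C\int_0^\tau e^{-\delta\tau'}d\tau'\Big)\Big(2-\frac1{|y|}\Big)\big(e^{-\delta\tau}|y|^{\delta-\al}+e^{-\al\tau}\big).$$
The gain $y\cdot\nabla(2-|y|^{-1})=|y|^{-1}$ dominates the terms of order $|y|^{-2}$, so this is a supersolution outside a large ball. For $K$ large it bounds $|v|$ on the parabolic boundary, and \eqref{point} follows.
\end{proof}

We also note that $\mathcal C_c^\infty$ functions are dense in any $\mathcal C^1$ submanifold of $\mathcal C_0$ of finite codimension. Indeed, the tangent space at a point has a complement spanned by $\mathcal C_c^\infty$ functions. By the implicit function theorem, any nearby $\mathcal C_c^\infty$ function can be moved onto the manifold by a small element of this complement.

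\subsection{Proof of Theorem \ref{thmmain}}

Part 1 was proved in section \ref{secspec}. Let $\Phi=\Phi_n$.

\step1 The manifold. The solution with data $\Phi$ blows up at $T=\frac12$, and has $\lambda=\frac12$ at time $\frac38$. For $(u_0,t_0,x_0)$ close to $(\Phi,\frac38,0)$, let
$$\mathcal G(u_0,t_0,x_0)(y)=2^{-\al}u\big(t_0,x_0+\tfrac y2\big)-\Phi(y).$$
By parabolic smoothing, $\mathcal G$ is $\mathcal C^1$ with values in $\mathcal C_0$. At the base point,
$$\mathcal G=0,\qquad\pa_{t_0}\mathcal G=4\Lambda\Phi,\qquad\nabla_{x_0}\mathcal G=2\nabla\Phi,\qquad D_{u_0}\mathcal G=e^{-(\log2)\LL}.$$
Write $u_0=\Phi+f+\psi$ with $\psi\in\mathcal U_n$ and $f\perp\mathcal U_n$. The condition $\mathcal G\in\mathcal W$ reads $\Pi\mathcal G=g((1-\Pi)\mathcal G)$. Its differential in $(\psi,t_0,x_0)$ is an isomorphism onto the range of $\Pi$. So it determines $(\psi,t_0,x_0)$ locally as a $\mathcal C^1$ function of $f$. We set $\mathcal M=\{\Phi+f+\psi(f)\}$ and $T=t_0+\frac18$.

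Let $U=\lambda^{-\al}\Phi((x-x_0)/\lambda)$ and $d=\lambda+|x-x_0|$. Then \eqref{point} reads
\begin{equation}\label{phys}
|u-U|\lesssim1+d^{\delta-\al},
\end{equation}
so $x_0$ is the only blow up point. Parts 2 and 3 now follow from Proposition \ref{LP}.

\step2 Sobolev norms. Take $x_0=0$. Let $\chi$ be a cut off equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. Set $w=u-\chi U$ and $F=\pa_tw-\Delta w$. By \eqref{tail} and $q'=O(r^{-2})$,
\begin{equation}\label{symbol}
|\nabla^i(\Phi-c_\Phi\la y\ra^{-\al})|\lesssim\la y\ra^{-\al-2-i},\qquad0\le i\le2.
\end{equation}
With \eqref{phys}, this gives
$$|F|\lesssim d^{\delta-\al-2},\qquad|\nabla F|\lesssim d^{-2}|\nabla w|+d^{\delta-\al-3}\qquad\text{for }|x|\le2.$$
For $|x|\ge2$, $F=|w|^{p-1}w$ and $w$ is bounded.

In particular $\|F\|_{L^2(|x|\le2)}\lesssim\lambda^{s_c+\delta-2}$. Since $s_c>1$, Duhamel's formula and Gronwall's lemma show that $w$ is bounded in $L^6$. Hence $\|F\|_{L^2(\R^3)}\lesssim\lambda^{s_c+\delta-2}$. For $1\le s<2$ with $s\ne s_c+\delta$, we deduce
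\begin{equation}\label{ws}
\|w(t)\|_{\dot H^s}\lesssim1+\int_0^t(t-t')^{-s/2}\lambda(t')^{s_c+\delta-2}dt'\lesssim1+\lambda^{s_c+\delta-s}.
\end{equation}
By Hardy's inequality $\|d^{-2}\nabla w\|_{L^2}\lesssim\lambda^{-5/4}\|w\|_{\dot H^{7/4}}$, so $\|\nabla F\|_{L^2}\lesssim\lambda^{s_c+\delta-3}$. Duhamel's formula then extends the final bound in \eqref{ws} to $s=2$.

By \eqref{symbol}, $(1-\chi)U$ is bounded in $\dot H^s$ for $s_c<s\le2$. Thus $\|v\|_{\dot H^s}=\lambda^{s-s_c}\|u-U\|_{\dot H^s}\to0$, the value $s=s_c+\delta$ following by interpolation.

For $1\le s\le s_c$, \eqref{symbol} and \eqref{ws} give
$$\|u\|_{\dot H^s}=c_\Phi\lambda^{s_c-s}\|\chi(\lambda y)\la y\ra^{-\al}\|_{\dot H^s}+O(1).$$
The Fourier transform of $\chi(\lambda y)\la y\ra^{-\al}$ is $O((\lambda+|\xi|)^{\al-3})$ and decays rapidly for $|\xi|\ge1$. It is equivalent to $c|\xi|^{\al-3}$, with $c>0$, for $\lambda\ll|\xi|\ll1$. This yields the bound for $s<s_c$ and the logarithmic growth for $s=s_c$. \qed

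\section{Construction of non radial profiles}\label{secbif}

We prove Theorem \ref{thmnonrad}. Let $n$ be even. By Proposition \ref{nonradial} there are $5<p'<p''$ with $\nu_n(p')<0<\nu_n(p'')$.

\step1 A compact fixed point problem. Fix $0<\gamma<\gamma'<\min(5\gamma,\frac2{p''-1})$, and let $\mathcal X$ be the subspace of axially symmetric functions in $\mathcal X_\gamma$. For $p\in[p',p'']$, set $K_p(f)=A^{-1}(f_+^p)$. This map is continuous in $(p,f)$ and $\mathcal C^1$ in $f$. By \eqref{res} it sends bounded sets to bounded subsets of $\mathcal X_{\gamma'}\cap W^{1,\infty}$, so it is compact on $\mathcal X$. Its non zero fixed points are positive, hence are profiles. They belong to $\mathcal X_\al$, by iterating \eqref{res}.

The curve $p\mapsto\Phi_n$ is continuous in $\mathcal X$. Indeed, it is continuous in $\mathcal C^1_{loc}$ by Theorem \ref{thmclass}. Since $|q|$ decreases after $t_\kappa$, smallness of $q$ at one large radius gives $\Phi_n\lesssim\la y\ra^{-\gamma'}$, locally uniformly in $p$.

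\step2 The change of index. We have $DK_p(\Phi_n)=A^{-1}(p\Phi_n^{p-1}\,\cdot)$. This operator is compact and self adjoint on $H^1_\rho$ for the scalar product $(Af,g)_\rho$. By Lemma \ref{linear}, its axially symmetric eigenfunctions with non zero eigenvalue lie in $\mathcal X$. So its eigenvalues in $\mathcal X$ which exceed $1$ are semisimple, and their number is the Morse index of $\LL_n$ on axially symmetric functions.

By Propositions \ref{radial} and \ref{nonradial}, this Morse index is $n+3$ at $p'$ and $n+2$ at $p''$, and $\LL_n$ has no kernel at these two exponents. The Leray--Schauder indices of the fixed point $\Phi_n$ at $p'$ and $p''$ are therefore opposite. By homotopy invariance \cite{Dei}, $\Phi_n$ cannot be isolated uniformly in $p\in[p',p'']$. So there are $p^{(i)}\to p_*$ and fixed points $\Psi_i$ of $K_{p^{(i)}}$, different from $\Phi_n$, which converge in $\mathcal X$ to the profile $\Phi_n$ for $p_*$.

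\step3 Conclusion. For $p$ close to $p_*$, Theorem \ref{thmclass} shows that $\Phi_n$ is the only radial profile whose value at the origin is close to $\Phi_n(0)$. Hence $\Psi_i$ is not radial for large $i$. Finally we apply Proposition \ref{LP} to $\Psi_i$. The manifold $\Psi_i+\mathcal W$ has finite codimension, so it contains $\mathcal C_c^\infty$ functions. The corresponding solutions satisfy \eqref{decomp} and \eqref{phys} with the profile $\Psi_i$. \qed

\end{document}
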